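\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\W}{\mathcal W}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\m}{\mathfrak m}

\title{\textsc{The Potts model on random planar maps\\ beyond four states}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the phase diagram of the random-cluster (Potts) model on random planar maps for every $q>4$. The first-order transition of the square lattice is replaced by two third-order transitions, at explicit temperatures. Between them, neither the configuration nor its dual percolates, the string susceptibility exponent is $1/2$, and the map converges to the Brownian tree. The exponent is $1/3$ at the two transitions and $-1/2$ elsewhere. In particular, the self-dual point is not the percolation threshold.
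\end{abstract}

\section{Introduction}

This paper is about the random-cluster model with cluster weight $q>4$ on a planar map which is itself random. For all values of the parameters, we compute the exponent of the partition function and decide whether the configuration percolates. We also find the order of the transitions, and the scaling limit of the map in the whole tree-like phase. The method comes from the work of Curien \& Kortchemski on percolation interfaces \cite{CK}, which builds on Borot, Bouttier \& Guitter \cite{BBG1,BBG2}: cut the map along necklaces of triangles, read the pieces as a branching process, and ask when this process is critical. Here we cut along all the interfaces at once. The branching process then has infinitely many types, but its growth rate is an explicit function of a conformal modulus.

\paragraph{The model.} Let $\m$ be a rooted planar map with vertex set $V(\m)$, loops and multiple edges being allowed, and let $A$ be a set of edges, called open. The \emph{primal clusters} are the $c(A)$ components of $(V(\m),A)$. The \emph{dual clusters} are the components of the dual map when only the duals of the closed edges are kept. By Euler's formula, primal and dual clusters are separated by $L=2c(A)+|A|-|V(\m)|$ interfaces. Throughout the paper,
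$$q>4,\qquad N=\sqrt q=2\cosh\vartheta\quad(\vartheta>0),\qquad u,v>0 .$$
We set
$$\wt(\m,A)=N^{L}\,u^{|V(\m)|}\,v^{|A|},\qquad Z_n=\sum_{\m\text{ with }n\text{ edges}}\ \sum_A\wt(\m,A),$$
and write $\mathbb P_n$ for the probability measure $\wt/Z_n$. Given $\m$, the set $A$ follows the random-cluster measure with cluster weight $q$ and edge weight $v\sqrt q$. When $q$ is an integer and $u=\sqrt q$, the number $Z_n$ is the sum over all maps of the Potts partition function at inverse temperature $\log(1+v\sqrt q)$. Planar duality exchanges $(u,v)$ and $(1/u,1/v)$, so $u=v=1$ is the \emph{self-dual point}.

\paragraph{More than four states.} On $\mathbb Z^2$ the model is critical at its self-dual point \cite{BDC}, and the transition is of first order when $q>4$ \cite{DGHMT}. On random maps, the model goes back to Kazakov \cite{Kaz}. See \cite{BBM,GJSZ,BBG2,BDS} for exact enumeration and for the critical behavior when $q<4$.

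For $q>4$, physicists expect the fluctuations of the lattice to destroy the first-order transition and to create a phase of ``branched polymers''. Wexler \cite{Wex} found such a phase at $q=\infty$, ending at a point with string susceptibility $1/3$, and Durhuus \cite{Dur} proposed a general mechanism behind this exponent. Simulations on triangulations with $q=10$ and $q=200$ show continuous transitions \cite{ATW}. A similar picture was derived for the $O(N)$ model with $N>2$ by Eynard \& Kristjansen \cite{EK} and Durhuus \& Kristjansen \cite{DK}.

The rigorous results that we know of on the large-scale behavior for $q>4$ concern the self-dual point, where Sheffield's bijection \cite{She} is available. There, Feng \cite{Feng} showed that the infinite map is tree-like, and convergence of finite maps to the Brownian tree was recently proved in \cite{OAI}. We treat all $u$ and $v$.

\paragraph{The two transitions.} For $0<s<\vartheta$, put
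\begin{equation}\label{eq:U}
P(s)=\sum_{k\in\mathbb Z}\frac1{\cosh^2(s/2+k\vartheta)},\qquad
U(s)=\frac{P'(s)\cosh(\vartheta-s)+P''(s)\sinh(\vartheta-s)}{P'(s)\cosh s-P''(s)\sinh s}.
\end{equation}
We will see that $U$ is a decreasing bijection from $(0,\vartheta)$ onto $(0,\infty)$. Define
$$v_+(u)=\frac{\sinh(\vartheta-s)}{\sinh s}\quad\text{where }U(s)=u,\qquad\qquad v_-(u)=\frac1{v_+(1/u)} .$$
We will also see that $v_-<v_+$. In particular $v_-<1<v_+$ when $u=1$.

\begin{theorem}[Critical exponents]\label{thm:exp}
There are constants $C,z_c>0$, depending on $q,u,v$, such that
$$Z_n\ \underset{n\to\infty}{\sim}\ C\,z_c^{-n}\,n^{\gamma-2},\qquad\text{where}\qquad
\gamma=\begin{cases}1/2&\text{if }v_-<v<v_+,\\ 1/3&\text{if }v=v_-\text{ or }v=v_+,\\ -1/2&\text{otherwise.}\end{cases}$$
For $v_-\le v\le v_+$ we have $z_c^{-1}=4(u+v)(\sqrt q+v+v^{-1})$.
\end{theorem}

To describe the geometry of the three phases, consider the percolation probability
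$$\Theta=\lim_{k\to\infty}\lim_{n\to\infty}\mathbb P_n(\text{the root edge is open and its cluster has more than $k$ edges}),$$
and let $\Theta^*$ be its analog for the dual configuration. We denote by $\mathcal T_{\mathbf e}$ the Brownian continuum random tree \cite{Ald}, with its mass measure.

\begin{theorem}[Percolation and scaling limit]\label{thm:geo}\leavevmode
\begin{enumerate}
\item[(i)] The limits above exist. We have $\Theta>0$ if and only if $v>v_+$, and $\Theta^*>0$ if and only if $v<v_-$.
\item[(ii)] Let $v_-<v<v_+$. Equip a map $M_n$ sampled from $\mathbb P_n$ with its graph distance and with the probability measure proportional to vertex degrees. For some $C'>0$,
$$n^{-1/2}\cdot M_n\ \xrightarrow[n\to\infty]{(d)}\ C'\cdot\mathcal T_{\mathbf e}$$
in the Gromov--Hausdorff--Prokhorov topology.
\end{enumerate}
\end{theorem}

Here is the heuristic picture. The clusters are arranged in a tree, and a map can be large for two reasons. One cluster may be large; the map is then a generic random map with small decorations, and $\gamma=-1/2$. Or the tree of clusters may be large; it then resembles a critical Galton--Watson tree with finite variance, and $\gamma=1/2$. At $v_\pm$ both things happen. The tree is critical and its offspring distribution has a $3/2$-stable tail, which gives the exponent $n^{-5/3}$, as for the tree of components in \cite{CK}. The growth rate of the tree of clusters will turn out to be smaller than $\sqrt q/2$, which is why this phase needs $q>4$.

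\begin{theorem}[Near-critical behavior]\label{thm:near}
For fixed $q$ and $u$, the free energy $v\mapsto-\log z_c$ is analytic away from $v_\pm$. It is of class $C^2$ on $(0,\infty)$, and its third derivative jumps at $v_-$ and at $v_+$. Moreover, when $u=1$,
$$v_+-1\ \underset{q\downarrow4}{\sim}\ \frac{32}{\pi}\exp\Big(-\frac{2\pi^2}{\sqrt{q-4}}\Big)\qquad\text{and}\qquad v_+\ \underset{q\to\infty}{\sim}\ \Big(\frac q{16}\Big)^{1/6}.$$
\end{theorem}

\paragraph{Strategy and organization of the paper.} Section 2 performs the surgery and derives a closed system of equations; this system is that of \cite{GJSZ,BBG2}. Section 3 computes the growth rate of the tree of clusters and finds all the parameters at which this tree is critical. The use of an annulus, and the observation that a special modulus produces $\gamma=1/2$ when $N>2$, are borrowed from \cite{EK}. Section 4 proves the theorems. Section 5 contains comments and conjectures, and two technical points are left to the appendix.

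\section{Decomposition of decorated maps}

\subsection{Necklace surgery}

Place a dual vertex in each face of $\m$ and join it to every corner of that face. This cuts the sphere into quadrangles, one for each edge $e$. In this quadrangle, draw the diagonal $e$ if $e$ is open and the dual diagonal otherwise. The resulting triangles are called primal or dual according to their diagonal side. Glued along their other sides only, they form $L$ cyclic strips, the \emph{necklaces}. Each necklace lies between a face of a primal cluster and a face of a dual cluster. If these faces have degrees $j$ and $k$, it has $j$ primal and $k$ dual triangles. (An isolated vertex is a cluster with one face, of degree $0$.) Since each necklace disconnects the sphere, clusters and necklaces are the vertices and edges of a tree. Conversely, gluing primal and dual maps along necklaces in a tree-like way produces a unique pair $(\m,A)$.

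We use the index $i=1$ for primal objects and $i=2$ for dual ones, and write $i'=3-i$. Let
$$u_1=u,\quad u_2=1,\quad t_1=zv,\quad t_2=z .$$
Give weight $u_i$ to each vertex and $t_i$ to each edge of a cluster of type $i$, and weight $N$ to each necklace. The product of these weights is $z^n\wt(\m,A)$.

Let $W^{(i)}_k$ be the total weight of a rooted cluster of type $i$ with root face of degree $k$, together with everything that fills its other faces. In particular $W^{(i)}_0=u_i$. To fill a face of degree $j\geq1$ with a marked side, we choose an integer $k\ge0$, the order of the $j+k$ triangles starting from the marked one, and the contents of the necklace, rooted at the corner facing the marked side. Such a face thus has weight $g^{(i)}_j=N\sum_k\binom{j+k-1}{k}W^{(i')}_k$. Equivalently,
\begin{equation}\label{eq:neck}
F_i(x):=\sum_{j\ge1}g_j^{(i)}x^{j-1}=N\sum_{k\ge0}W^{(i')}_k(1-x)^{-k-1}.
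\end{equation}
In turn, $W_k^{(i)}$ counts planar maps with face weights $g^{(i)}$. So $F=(F_1,F_2)$ satisfies an equation
$$F=\Phi(z,F),$$
where $\Phi$ is a power series with nonnegative coefficients in $z$ and the $g_j^{(i)}$. Iterating $\Phi$ from $0$ counts trees of clusters of increasing height. Hence $F$ is the smallest nonnegative fixed point of $\Phi$, for the coefficientwise order.

Finally, write $Z(z)=\sum_{n\geq1} Z_nz^n=Z^{(1)}+Z^{(2)}$, according to whether the root edge is open or closed, and let $z_c>0$ be the radius of convergence of $Z$. Closing a root face of degree $2$ gives
\begin{equation}\label{eq:Z}
W_2^{(i)}=t_i\big(u_i^2+Z^{(i)}\big).
\end{equation}

\subsection{Enumerative results}

In this subsection we drop the index $i$. Fix $t,u>0$ and a series $F(x)=\sum g_jx^{j-1}$ with positive coefficients. Let $W_k$ be the weight of the rooted maps with root face of degree $k$, with weight $u$ per vertex, $t$ per edge and $g_j$ per non-root face of degree $j$. For $R>0$ and $S\in\mathbb R$, set $a=S-2\sqrt R$, $b=S+2\sqrt R$ and $I=[a,b]$. With $x=S+2\sqrt R\cos\theta$, introduce the averages
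$$\av f=\frac1\pi\int_0^\pi f\,d\theta,\qquad \av f_\pm=\av{f\cdot(1\pm\cos\theta)} .$$
The Bouttier--Di Francesco--Guitter equations are
\begin{equation}\label{eq:BDG}
S=t\av F,\qquad R=tu+t\sqrt R\,\av{F\cos\theta}.
\end{equation}
Their right-hand sides are understood termwise, as power series in $R,S$ with nonnegative coefficients. We use two known facts, see \cite{BDG}, \cite[Proposition 1]{Mie}, \cite{BBG2} and \cite{BCM}.
\begin{enumerate}
\item[(B1)] The $W_k$ are all finite if and only if \eqref{eq:BDG} has a solution in $(0,\infty)^2$. In that case there is a smallest solution $(R,S)$. It is given by power series in $t,u,(g_j)$ with nonnegative coefficients, $R$ being divisible by $u$. It is the only solution at which the Jacobian matrix of the right-hand sides has spectral radius at most $1$.
\item[(B2)] For this solution, $\partial_uW_k=\av{x^k}$.
\end{enumerate}
As $S>0$, we have $|a|<b$. Integrating (B2) gives $W_k\le ub^k$ and $W_k^{1/k}\to b$.

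Now let $F$ be any function holomorphic near $I$, and let $\sigma(y)=\sqrt{(y-a)(y-b)}\sim y$, with its cut on $I$. Define
\begin{equation}\label{eq:W}
\mathcal Cf(y)=\frac1{2\pi\sigma(y)}\int_I\frac{f(x)|\sigma(x)|}{y-x}\,dx,\qquad \W=\frac u\sigma+\mathcal C\Big(F-\frac xt\Big),
\end{equation}
$$E^\pm=u\pm\sqrt R\,\Big\langle F-\frac xt\Big\rangle_\pm,\qquad m^\pm=\frac1t-\av{F'}_\pm .$$
The numbers $E^+$ and $E^-$ are the values of $\sigma\W$ at $b$ and $a$, and \eqref{eq:BDG} is equivalent to $E^+=E^-=0$. The Jacobian in (B1) has eigenvalues $t\av{F'}_\pm$, so the condition in (B1) reads $m^+\ge0$. If $F''>0$ on $I$, as will be the case below, then $m^->m^+$.

We record three computations. First, differentiating under the integral sign gives, for every function $f$ and every number $u$,
\begin{equation}\label{eq:stat}
\partial_b\Big(\frac u\sigma+\mathcal Cf\Big)=\frac{u+\sqrt R\av f_+}{2(y-b)\sigma(y)},\qquad
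\partial_a\Big(\frac u\sigma+\mathcal Cf\Big)=\frac{u-\sqrt R\av f_-}{2(y-a)\sigma(y)}.
\end{equation}
So \emph{$\W$ is stationary in $a$ and $b$ when $E^\pm=0$.} Second, assume that $E^\pm=0$, and use the identity $\av{f\cos\theta}=2\sqrt R\av{f'\sin^2\theta}$. For fixed $u$, the equations $dE^\pm=0$ become
\begin{equation}\label{eq:ends}
m^+db=\av{dF+x\,dt/t^2}_+,\qquad m^-da=\av{dF+x\,dt/t^2}_- .
\end{equation}
Third, still when $E^\pm=0$, put $f=F-x/t$ and insert $|\sigma(x)|^2=(y-x)(y+x-2S)-\sigma(y)^2$ in \eqref{eq:W}. Near $I$ we find
\begin{equation}\label{eq:local}
\W=-\tfrac12(f+M\sigma),\qquad M(y)=\Big\langle\frac{f(x)-f(y)}{y-x}\Big\rangle,\qquad M(b)=m^+,\quad M(a)=m^-,
\end{equation}
the last two values coming from an integration by parts.

\begin{lemma}\label{lem:W}
Assume that the $W_k$ are finite and that $F$ has radius of convergence larger than $b$. Then $\sum_kW_ky^{-k-1}=\W(y)$ for $|y|>b$. The termwise derivatives of this series with respect to $g_j$ and $t$ are $\mathcal C(x^{j-1})$ and $\mathcal C(x)/t^2$.
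\end{lemma}

\begin{proof}
When one of the parameters $u,t,g_j$ is lowered, $a$ and $b$ depend analytically on it, and they are left-continuous at the original value by (B1). By stationarity, the total derivative of $\W$ in $u$ is $1/\sigma(y)=\sum\av{x^k}y^{-k-1}$. Since $\W\to0$ as $u\to0$, the first claim follows from (B2). The second one follows from stationarity and monotone convergence.
\end{proof}

\subsection{A closed system}

We return to the decorated maps and attach the notation above to each of the two types.

\begin{lemma}\label{lem:finite}
We have $z_c<\infty$. For $0<z\le z_c$ all the $W_k^{(i)}$ and $g_j^{(i)}$ are finite, and $b_1+b_2\le1$. This inequality is strict when $z<z_c$.
\end{lemma}

\begin{proof}
Let $z<z_c$. Every $g_j^{(i)}$ occurs in $Z^{(i)}$, so it is finite, and so are the $W_k^{(i)}$ by \eqref{eq:neck}. As $\av{F_i}$ is finite, $F_i$ converges on $[0,b_i)$. By \eqref{eq:neck}, its radius of convergence is $1-b_{i'}$. Hence $b_1+b_2\le1$, and the inequality is strict because $b_i$ is strictly increasing in $z$. The bounds $t_iu_i\le R_i\le1$ and $W^{(i)}_k\le u_ib_i^k$ show that $z_c<\infty$ and allow us to let $z\uparrow z_c$.
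\end{proof}

\begin{definition}
A \emph{solution} at $z$ is a tuple $X=(F_1,F_2,a_1,b_1,a_2,b_2)$ with $|a_i|<b_i$ and $b_1+b_2<1$, such that
\begin{equation}\label{eq:sys}
F_{i'}(x)=N\W_i(1-x)\qquad\text{and}\qquad E_i^+=E_i^-=0\qquad(i=1,2),
\end{equation}
where $\W_i$ is defined by \eqref{eq:W}.
\end{definition}

By Lemmas \ref{lem:W} and \ref{lem:finite}, the generating series form a solution $X(z)$ for $z<z_c$.

To linearize \eqref{eq:sys} around a solution, choose $r_i>b_i$ with $r_1+r_2<1$. Let $H_i$ be the Banach space of series $\sum f_jx^j$ with $\sum|f_j|r_i^j<\infty$, and let $H=H_1\times H_2$. The equations \eqref{eq:sys} are analytic in $(X,z,v)$, with $F\in H$. Set
$$K_if(y)=N\,\mathcal C_if(1-y),\qquad K(f_1,f_2)=(K_2f_2,K_1f_1),\qquad \xi=\Big(\frac x{zt_1},\frac x{zt_2}\Big).$$
The operator $K$ is compact on $H$, since $K_if$ is holomorphic on the disk of radius $1-b_i>r_{i'}$. By \eqref{eq:stat} and \eqref{eq:ends}, the linearized system for fixed $v$ is
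\begin{equation}\label{eq:lin}
(1-K)\delta=\xi\,dz,\qquad m_i^+db_i=\av{\delta_i}_+,\qquad m_i^-da_i=\av{\delta_i}_-,\qquad\text{where }\delta=dF+\xi\,dz .
\end{equation}

\section{The tree of clusters}

By Lemma \ref{lem:W}, $K$ is the Jacobian matrix of $\Phi$. In other words, it is conjugate to the mean matrix of the multitype Galton--Watson tree formed by the clusters under the weights $z^n\wt$. We now compute its spectral radius $\lambda$ and find when $\lambda=1$.

\subsection{The growth rate}

The operator $K$ also acts compactly on $C(I_1)\times C(I_2)$, with the same nonzero spectrum. Each $K_i$ sends nonzero nonnegative functions to positive increasing functions. We apply the Krein--Rutman theorem to $K_2K_1$. It shows that $\lambda$ is an algebraically simple eigenvalue of $K$, and the only one with a nonnegative eigenvector $f^*$. The components of $f^*$ are positive and increasing. There is also a linear form $\ell$ with $\ell K=\lambda\ell$, which is positive on nonzero nonnegative pairs of functions. Since $S_i>0$, symmetrizing the integral in \eqref{eq:W} around $S_i$ shows that $K\xi>0$. Hence $\ell(\xi)>0$.

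It is convenient to draw the two intervals on the same line:
$$J_1=[x_1,x_2]=I_1,\qquad J_2=[x_3,x_4]=1-I_2,\qquad x_2<x_3 .$$
Put $Y_1(x)=\W_1(x)$ and $Y_2(x)=-\W_2(1-x)$. Then $Y_i$ is bounded and holomorphic off $J_i$, we have $Y_i\sim u_i/x$ at infinity, and the boundary values from above and below satisfy
\begin{equation}\label{eq:RH}
Y_1^++Y_1^--NY_2=\frac x{t_1}\ \text{ on }J_1,\qquad Y_2^++Y_2^--NY_1=\frac{x-1}{t_2}\ \text{ on }J_2 .
\end{equation}
Conversely, these properties imply \eqref{eq:sys}. Indeed $\sigma_i\W_i$ is determined by its jump across $I_i$ and its limit at infinity, and $\W_i$ is bounded exactly when $E_i^\pm=0$.

The same reasoning applies to the linear problem. Given constants $\omega_1,\omega_2$, consider functions $h_i$ which are holomorphic off $J_i$, are $O(x^{-2})$ at infinity, blow up at most like an inverse square root at the ends of $J_i$, and satisfy
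\begin{equation}\label{eq:RHlin}
h_i^++h_i^--Nh_{i'}=\omega_i\quad\text{on }J_i\qquad(i=1,2).
\end{equation}
Setting $f_1(x)=-Nh_2(x)-\omega_1$ and $f_2(y)=Nh_1(1-y)+\omega_2$, we get
\begin{equation}\label{eq:dict}
h_1=\mathcal C_1f_1,\qquad h_2(x)=-\mathcal C_2f_2(1-x),\qquad (1-K)f=(-\omega_1,\omega_2).
\end{equation}

Let $\zeta$ be the conformal map from the Riemann sphere minus $J_1\cup J_2$ onto an annulus $\{p<|\zeta|<1\}$, such that $x_1,x_2,x_3,x_4$ go to $-1,1,p,-p$. The number $p$ is the elliptic nome associated with the cross-ratio
$$\chi=\frac{|I_1|}{|I_1|+1-b_1-b_2}\cdot\frac{|I_2|}{|I_2|+1-b_1-b_2}\ \in(0,1).$$
Thus $p$ is analytic in $\chi$, has a positive derivative, and increases from $0$ to $1$, see \cite[Chapter 4]{Ahl}.

\begin{proposition}\label{prop:lambda}
We have $\displaystyle\lambda=\frac N{p+p^{-1}}$. In particular, $\lambda\le1$ if and only if $p\le e^{-\vartheta}$.
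\end{proposition}

\begin{proof}
The two sides of $J_1$ are exchanged by $\zeta\mapsto1/\zeta$, and those of $J_2$ by $\zeta\mapsto p^2/\zeta$. Hence
$$G_1=\zeta+p^2/\zeta\qquad\text{and}\qquad G_2=p(\zeta+1/\zeta)$$
are holomorphic functions of $x$ off $J_1$ and off $J_2$ respectively, including at infinity. They satisfy
\begin{equation}\label{eq:G}
G_i^++G_i^-=(p+p^{-1})\,G_{i'}\quad\text{on }J_i .
\end{equation}
So $h_i=dG_i/dx$ solves \eqref{eq:RHlin} with $\omega=0$ and with $p+p^{-1}$ in place of $N$. On $J_i$ we have $G_{i'}=2p\cos(\arg\zeta)$, so $G_2$ increases on $J_1$ and $G_1$ decreases on $J_2$. The pair $-f$ in \eqref{eq:dict} is therefore a nonnegative eigenvector of $K$ with eigenvalue $N/(p+p^{-1})$.
\end{proof}

\subsection{Stable solutions}

We say that a solution is \emph{stable} if $F_1,F_2$ have positive Taylor coefficients, $m_1^+,m_2^+\ge0$, and $\lambda\le1$.

\begin{proposition}\label{prop:stable}\leavevmode
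\begin{enumerate}
\item[(i)] For $0<z\le z_c$, the generating series form a stable solution $X(z)$, and $\lambda<1$ if $z<z_c$.
\item[(ii)] If $X$ is a stable solution at $z$, then $z\le z_c$ and $X=X(z)$.
\item[(iii)] At $z=z_c$ we have $\lambda=1$ or $m_1^+m_2^+=0$.
\item[(iv)] The critical solution $X(z_c)$ depends continuously on $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $z<z_c$, \eqref{eq:lin} gives $(1-K)\,dF/dz=K\xi$. Both $dF/dz$ and $K\xi$ are positive on $I_1$ and $I_2$, the former by \eqref{eq:neck}. Applying $\ell$ shows that $\lambda<1$. Thus $p<e^{-\vartheta}$, and $\chi$ stays bounded away from $1$. Since $|I_i|\ge4\sqrt{t_iu_i}$, the gap $1-b_1-b_2$ stays bounded away from $0$ as $z\uparrow z_c$. So $X(z_c)$ is a solution too, with $\lambda\le1$. The inequality $m_i^+\ge0$ is (B1).

(ii) By (B1) and Lemma \ref{lem:W}, the pair $F$ in $X$ is a fixed point of $\Phi$. So it dominates the smallest fixed point $F^0$, which is therefore finite, and $z\le z_c$. Suppose that $D=F-F^0\ne0$. By \eqref{eq:neck}, $D\ge0$ on $I_1$ and $I_2$. For $y\in I_{i'}$, the function $\varepsilon\mapsto\Phi(z,F^0+\varepsilon D)_{i'}(y)$ is a power series with nonnegative coefficients. It is strictly convex on $[0,1]$ if $D_i\neq0$, and its left derivative at $1$ is $K_iD_i(y)$. Hence $KD-D$ is nonnegative and nonzero. Applying $\ell$ gives $\lambda>1$, a contradiction.

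(iii) Otherwise \eqref{eq:lin} is invertible in $dX$. The implicit function theorem then extends $X(z)$ analytically across $z_c$. By \eqref{eq:Z} and \eqref{eq:W} the same holds for $Z$, which contradicts Pringsheim's theorem.

(iv) Multiplying $v$ by $\kappa>1$ multiplies $Z_n$ by a number in $[1,\kappa^n]$, so $z_c$ is continuous in $v$. Let $v_k\to v$. The critical solutions have bounded endpoints, and $R_i$, $S_i$ and the gap are bounded below. The bound $W_j^{(i)}\le u_ib_i^j$ provides subsequential limits in $H$. Any such limit is a stable solution at $(z_c(v),v)$, and (ii) identifies it.
\end{proof}

\subsection{When the tree is critical}

\begin{proposition}\label{prop:explicit}
The function $U$ is a bijection from $(0,\vartheta)$ onto $(0,\infty)$ with $U'<0$, and $v_-<v_+$. The critical solution has $\lambda=1$ if and only if $v_-\le v\le v_+$. In that case $z_c^{-1}=4(u+v)(N+v+v^{-1})$, and we have $m_1^+=0$ only at $v=v_+$ and $m_2^+=0$ only at $v=v_-$. Moreover $m_1^+\asymp v_+-v$ as $v\uparrow v_+$.
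\end{proposition}

\begin{proof}
\emph{Step 1: a family of solutions.} Take two intervals $J_1<J_2$ with $p=e^{-\vartheta}$, and write $\zeta(\infty)=-e^{-s}$ with $0<s<\vartheta$. Every such $s$ occurs, and $s$ determines the pair of intervals up to an increasing affine map. The map $\zeta$ sends the upper half-plane to the lower half-annulus. Computing imaginary parts, we get
$$\Gamma_1:=G_1-G_1(\infty)=\int_{J_1}\frac{e_1(r)\,dr}{x-r},\qquad \Gamma_2:=G_2-G_2(\infty)=-\int_{J_2}\frac{e_2(r)\,dr}{x-r},$$
where $e_i$ is positive inside $J_i$ and vanishes exactly like a square root at both ends. For $\alpha>0$ and $x_0\in\mathbb R$, define
\begin{equation}\label{eq:Y}
Y_1=\alpha\int_{J_1}\frac{(x_0-r)e_1(r)}{x-r}\,dr,\qquad Y_2=\alpha\int_{J_2}\frac{(r-x_0)e_2(r)}{x-r}\,dr .
\end{equation}
Let $w=1/(x-x_0)$. Then $Y_i=\alpha\big((x_0-x)\Gamma_i+\partial_wG_i|_{w=0}\big)$, so $Y_i\sim u_i/x$ with $u_i=-\frac\alpha2\,\partial_w^2G_i|_{w=0}$.

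Near $x=\infty$, use the local coordinate $s$ given by $\zeta=-e^{-s}$. In this coordinate $G_1=-2p\cosh(\vartheta-s)$ and $G_2=-2p\cosh s$. Let $w_s>0$ and $w_{ss}$ be the first two derivatives of $w$ at the point $x=\infty$, and let $\psi=w_{ss}/w_s$. The chain rule gives
\begin{equation}\label{eq:masses}
u_1=\frac{\alpha p}{w_s^2}\big(\cosh(\vartheta-s)+\psi\sinh(\vartheta-s)\big),\qquad u_2=\frac{\alpha p}{w_s^2}\big(\cosh s-\psi\sinh s\big).
\end{equation}
By \eqref{eq:G}, we have $Y_i^++Y_i^--NY_{i'}=(x-c_i)/t_i$ on $J_i$, where
\begin{equation}\label{eq:t}
\frac1{t_1}=4\alpha p\sinh\vartheta\sinh s,\qquad \frac1{t_2}=4\alpha p\sinh\vartheta\sinh(\vartheta-s),\qquad v=\frac{t_1}{t_2}=\frac{\sinh(\vartheta-s)}{\sinh s},
\end{equation}
$$c_1=x_0-\frac{v+N/2}{w_s\sinh\vartheta},\qquad c_2=x_0+\frac{v^{-1}+N/2}{w_s\sinh\vartheta}.$$

Suppose now that $x_2\le x_0\le x_3$. We move $J_1,J_2,x_0$ by an affine map so that $c_1=0$ and $c_2=1$, and then choose $\alpha$ so that $u_2=1$. Then \eqref{eq:RH} holds with $z=t_2$ and $u=u_1$. Both densities in \eqref{eq:Y} are nonnegative. Therefore $F_i>0$ on $I_i$, so that $S_i=t_i\av{F_i}>0$ and $|a_i|<b_i<1$. It also follows that the Taylor coefficients of $F_i$ are positive. By \eqref{eq:local}, $m_1^+$ and $m_2^+$ are positive multiples of $x_0-x_2$ and $x_3-x_0$. We have built a stable solution with $\lambda=1$. By Proposition \ref{prop:stable}, it is $X(z_c)$.

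To compute $z_c$, set $Q=N+v+v^{-1}$. By \eqref{eq:t}, $Q=\sinh^2\vartheta/(\sinh s\,\sinh(\vartheta-s))$, and $c_2-c_1=1$ gives $w_s=Q/\sinh\vartheta$. Eliminating $\psi$ in \eqref{eq:masses} yields $(u+v)\sinh s=\alpha p\sinh^3\vartheta/Q^2$. With \eqref{eq:t}, this gives $1/z_c=4(u+v)Q$.

\emph{Step 2: there are no others.} Let $(\tilde Y_1,\tilde Y_2)$ come from a stable solution with $\lambda=1$, and consider the functions \eqref{eq:Y} on the same intervals. Both $d\tilde Y/dx$ and $dY/dx$ solve \eqref{eq:RHlin}, with positive constants $\omega_i$. By \eqref{eq:dict}, these constants satisfy $\ell(-\omega_1,\omega_2)=0$, which fixes their ratio. So for a suitable $\alpha>0$ the two problems are the same. As $\lambda$ is a simple eigenvalue, $\tilde Y-Y$ is then a multiple of $(\Gamma_1,\Gamma_2)$. Since $\partial_{x_0}Y_i=\alpha\Gamma_i$, we have $\tilde Y=Y$ for a suitable $x_0$. Finally, $m_1^+,m_2^+\ge0$ forces $x_2\le x_0\le x_3$.

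\emph{Step 3: the range of parameters.} By \eqref{eq:t}, $v$ determines $s$. For fixed $s$, the ratio
$$u=\int_{J_1}(x_0-r)e_1(r)\,dr\Big/\int_{J_2}(r-x_0)e_2(r)\,dr$$
has a positive derivative in $x_0\in[x_2,x_3]$. Let us compute it at $x_0=x_2$. The series
$$P=-4\sum_{k\in\mathbb Z}\frac{\zeta p^{2k}}{(1-\zeta p^{2k})^2}$$
is invariant under $\zeta\mapsto1/\zeta$ and $\zeta\mapsto p^2/\zeta$. Its only pole in the closed annulus is a double pole at $\zeta=1$. So it is a rational function of $x$ with a single simple pole at $x_2$, that is, an affine function of $w$. At $\zeta=-e^{-s}$ it equals $P(s)$. Hence $\psi=P''(s)/P'(s)$, and $u=U(s)$ by \eqref{eq:masses}.

We also have $U(s)=\partial_P^2G_1/\partial_P^2G_2$ at the point $P(s)$. In the coordinate $P$, the two slits and the functions $G_i$ do not depend on $s$. The slits lie on opposite sides of $P(s)$, and $P(s)$ moves with nonzero speed from the first to the second as $s$ increases. By Cauchy's formula, $|\partial_P^2G_i|=2\int e_i\,|P(s)-P'|^{-3}dP'$, where $P'$ runs over the $i$-th slit. This quantity has a negative derivative in $s$ for $i=1$ and a positive one for $i=2$. It tends to infinity when $P(s)$ reaches the $i$-th slit. This proves the claims on $U$.

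Exchanging the two types, we get $u=1/U(\vartheta-s)$ at $x_0=x_3$. So $\lambda=1$ occurs exactly when
$$U(s)\le u\le 1/U(\vartheta-s),$$
and this interval is never reduced to a point. The two inequalities read $v\le v_+$ and $v\ge v_-$, and so $v_-<v_+$. Finally, $m_1^+\asymp x_0-x_2\asymp u-U(s)\asymp v_+-v$ as $v\uparrow v_+$.
\end{proof}

\subsection{Absence of coexistence}

It remains to decide which clusters are critical when the tree is not.

\begin{lemma}\label{lem:coex}
A stable solution with $\lambda<1$ cannot have $m_1^+=m_2^+=0$.
\end{lemma}

\begin{proof}
Suppose that it does. By \eqref{eq:local}, $Y_1''$ at $x_2$ and $Y_2''$ at $x_3$ blow up at most like an inverse square root. Let $c=x_1+x_4-\frac12$ and
$$h_i=\frac d{dx}\Big((x-x_1)(x_4-x)\,Y_i'+(x-c)\,Y_i\Big).$$
The bracket is holomorphic at infinity, so $h_i=O(x^{-2})$. By \eqref{eq:RH}, the pair $h$ solves \eqref{eq:RHlin} with $\omega_1=1/(2t_1)$ and $\omega_2=-1/(2t_2)$. Since $\lambda<1$, the pair $f=\sum_kK^k(-\omega_1,\omega_2)$ in \eqref{eq:dict} is negative. Formula \eqref{eq:W} then shows that $h_1\sim-C_1(x_1-x)^{-1/2}$ as $x\uparrow x_1$ and $h_2\sim C_2(x-x_4)^{-1/2}$ as $x\downarrow x_4$, with $C_1,C_2>0$.

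On the other hand $m_i^->0$. By \eqref{eq:local}, both $Y_1'$ at $x_1$ and $Y_2'$ at $x_4$ tend to $-\infty$ like an inverse square root. From the definition of $h_i$, the ratios $h_1/Y_1'$ at $x_1$ and $h_2/Y_2'$ at $x_4$ have the same limit, namely $\frac12(x_1+x_4)-c$. This number would be both positive and negative.
\end{proof}

\begin{proposition}\label{prop:phases}
The critical solution satisfies
\begin{enumerate}
\item[(A)] $\lambda=1$, $m_1^+>0$, $m_2^+>0$ if $v_-<v<v_+$;
\item[(B)] $\lambda<1$, $m_1^+=0$, $m_2^+>0$ if $v>v_+$;
\item[(C)] $\lambda=1$, $m_1^+=0$, $m_2^+>0$ if $v=v_+$.
\end{enumerate}
For $v<v_-$ and $v=v_-$, the statements (B) and (C) hold with the two types exchanged.
\end{proposition}

\begin{proof}
Cases (A) and (C) are in Proposition \ref{prop:explicit}, which also gives $\lambda<1$ for $v>v_+$. By Proposition \ref{prop:stable} and Lemma \ref{lem:coex}, the sets $\{m_1^+=0\}$ and $\{m_2^+=0\}$ are disjoint, are closed in $(v_+,\infty)$, and cover this interval. So one of them is empty. It is the second one, because $m_2^+>0$ near $v_+$ by continuity. The case $v\le v_-$ is symmetric.
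\end{proof}

\section{Study of large maps}

By duality, it suffices to treat the cases (A), (B) and (C). The letter $c$ stands for positive constants.

\subsection{The critical exponents}\label{sec:exp}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
We first solve \eqref{eq:lin} at $z_c$. In cases (A) and (C), applying $\ell$ gives $dz=0$, so $\delta$ is a multiple of $f^*$. In case (A), this multiple determines the $da_i$ and $db_i$. In case (C) it vanishes, since $\av{\delta_1}_+=0$. In case (B), we have $\delta=\varphi\,dz$ with
$$\varphi=(1-K)^{-1}\xi=\xi+\sum_{k\ge1}K^k\xi .$$
As $\av{\varphi_1}_+>0$, we get $dz=0$ again. So the kernel of \eqref{eq:lin} is always one-dimensional. In cases (B) and (C), only $db_1$ is nonzero on it.

The differential of \eqref{eq:sys} in $(X,z)$ is a Fredholm operator of index $1$, so it is onto. Near $(X(z_c),z_c)$, the solutions of \eqref{eq:sys} thus form an analytic curve, with a parameter $\tau$ vanishing at this point. The curve contains $(X(z),z)$ for $z<z_c$ close to $z_c$. We denote derivatives in $\tau$ by dots and put $\delta=\dot F+\xi\dot z$.

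Since $\lambda$ is a simple eigenvalue, $\Pi=(1-\lambda)(1-K)^{-1}\xi$ is analytic along the curve. At $\tau=0$ we have $\av{\Pi_1}_+>0$, and $\Pi=cf^*$ if $\lambda=1$. By \eqref{eq:lin},
\begin{equation}\label{eq:curve}
(1-\lambda)\,\delta=\dot z\,\Pi .
\end{equation}
Extracting the coefficient of $y^{-3}$ in \eqref{eq:W} and using stationarity, we also have
\begin{equation}\label{eq:W2}
\dot W_2^{(i)}=\Lambda_i(\delta_i),\qquad\text{where}\quad\Lambda_i(f)=\frac1{2\pi}\int_{I_i}f(x)(x+S_i)|\sigma_i(x)|\,dx .
\end{equation}
Note that $\Lambda_i(f)>0$ when $f$ is positive and increasing.

\emph{Case (A).} Normalize $\tau$ so that $\delta=f^*$ at $\tau=0$. Since $f_i^*$ is positive and increasing and $m_i^->m_i^+>0$, we have $\dot b_i>\dot a_i>0$. The intervals grow and the gap shrinks, so $\dot\lambda(0)>0$. By \eqref{eq:curve}, $z_c-z\sim c\tau^2$. The generating series correspond to $\tau<0$, and $\dot Z(0)>0$ by \eqref{eq:Z} and \eqref{eq:W2}. Hence
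$$Z(z)=Z(z_c)-c(z_c-z)^{1/2}+O(z_c-z).$$

In the two other cases we take $\tau=b_1-b_1(z_c)$, and write $m=m_1^+$. At $\tau=0$ the other unknowns have zero derivative. Therefore $\dot\lambda(0)>0$ and $\dot m(0)=-\frac12\av{F_1''\cdot(1+\cos\theta)^2}<0$. Since $m=\av{\delta_1}_+$ by \eqref{eq:lin}, equation \eqref{eq:curve} gives
\begin{equation}\label{eq:zdot}
\dot z=\frac{(1-\lambda)\,m}{\av{\Pi_1}_+},\qquad\delta=\frac{m\,\Pi}{\av{\Pi_1}_+}.
\end{equation}

\emph{Case (C).} Here $\dot z\sim c\tau^2$ and $\delta\sim-c\tau f^*$. By \eqref{eq:W2},
$$Z(z)=Z(z_c)-c(z_c-z)^{2/3}+O(z_c-z).$$

\emph{Case (B).} Here $z_c-z\sim c\tau^2$. The derivatives $dF/dz=\varphi-\xi$ and $dW_2^{(i)}/dz=\Lambda_i(\varphi_i)$ are analytic in $\tau$. Differentiate $(1-K)\varphi=\xi$ at $\tau=0$, using \eqref{eq:stat} with $u=0$. We get $(1-K)\dot\varphi=(0,\eta)$, where
$$\eta(y)=\frac{N\sqrt{R_1}\,\av{\varphi_1}_+}{2(1-y-b_1)\,\sigma_1(1-y)}$$
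is positive and increasing on $I_2$. So both components of $\dot\varphi(0)$ are positive and increasing. Using \eqref{eq:stat} once more,
\begin{equation}\label{eq:extra}
\frac d{d\tau}\frac{dW_2^{(i)}}{dz}\Big|_{\tau=0}=\Lambda_i(\dot\varphi_i)+\mathbf 1_{i=1}\,\frac{b_1+S_1}2\sqrt{R_1}\,\av{\varphi_1}_+>0 .
\end{equation}
Hence $Z'(z)=Z'(z_c)-c(z_c-z)^{1/2}+O(z_c-z)$.

In all three cases, the expansion is a convergent Puiseux series. By Lemma \ref{lem:circle} in the appendix, $z_c$ is the only singularity on the circle $|z|=z_c$. The transfer theorem \cite[Chapter VI]{FS} gives the factors $n^{-3/2}$, $n^{-5/3}$ and $n^{-5/2}$ in cases (A), (C) and (B). The value of $z_c$ was found in Proposition \ref{prop:explicit}.
\end{proof}

\subsection{Percolation}

\begin{proof}[Proof of Theorem \ref{thm:geo} (i)]
For a series $G(z)$, write $[G]=\lim_n([z^n]G)/Z_n$. The transfer theorem also applies to the $g_j^{(i)}$ and $W_2^{(i)}$, so these limits exist. By Section \ref{sec:exp}, the series $[F_i]=\sum_j[g_j^{(i)}]x^{j-1}$ and the number $[W_2^{(i)}]$ are as follows, up to a common positive factor. In cases (A) and (C) they are $f_i^*$ and $\Lambda_i(f_i^*)$. In case (B) they are $\dot\varphi_i(0)$ and the right-hand side of \eqref{eq:extra}.

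Fix a rooted map $\mathfrak c$. The decorated maps whose root edge belongs to a cluster of type $i$ equal to $\mathfrak c$ have generating series
$$Z_{\mathfrak c}=u_i^{|V(\mathfrak c)|}\,t_i^{|E(\mathfrak c)|}\prod_{f\text{ face of }\mathfrak c}g^{(i)}_{\deg f}.$$
This is a finite product, so its leading singular term is given by the chain rule: $[Z_{\mathfrak c}]=\sum_j[g_j^{(i)}]\,\partial Z_{\mathfrak c}/\partial g_j^{(i)}$ at $z_c$. All the terms are nonnegative. Summing over $\mathfrak c$ and using \eqref{eq:Z} and Lemma \ref{lem:W}, we get $\sum_{\mathfrak c}[Z_{\mathfrak c}]=\Lambda_i([F_i])/t_i$. The limiting probability that the root edge is in a large cluster of type $i$ is thus
$$[Z^{(i)}]-\sum_{\mathfrak c}[Z_{\mathfrak c}]=\frac{[W_2^{(i)}]-\Lambda_i([F_i])}{t_i}.$$
This is positive in case (B) with $i=1$, because of the last term in \eqref{eq:extra}. It is zero in all the other cases.
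\end{proof}

\subsection{The order of the transitions}

\begin{proof}[Proof of Theorem \ref{thm:near}]
On $[v_-,v_+]$ the free energy is explicit. Near a point of type (B) or (C), let $v$ vary too. The solutions of \eqref{eq:sys} then form an analytic surface with coordinates $(v,\tau)$, on which \eqref{eq:zdot} holds. By Proposition \ref{prop:stable} (iv), this surface contains the nearby critical solutions. Since $\dot m<0$, the equation $m=0$ defines an analytic curve $\tau=\tau_1(v)$. We have $z_c=z(v,\tau_1(v))$ for $v\ge v_+$, which proves analyticity on $(v_+,\infty)$.

Near $v_+$, since $\dot\lambda>0$, the equation $\lambda=1$ defines a second analytic curve $\tau=\tau_2(v)$, and $z_c=z(v,\tau_2(v))$ for $v\le v_+$. The last claim of Proposition \ref{prop:explicit} shows that $\tau_1-\tau_2$ has a simple zero at $v_+$. By \eqref{eq:zdot}, $\dot z$ is the product of $(\tau-\tau_1)(\tau-\tau_2)$ and a positive analytic function. Integrating between $\tau_1$ and $\tau_2$, we see that the two analytic expressions for $z_c$ differ by a function with a zero of order exactly $3$ at $v_+$. The asymptotics of $v_+$ are computed in the appendix.
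\end{proof}

\subsection{The scaling limit}

For the metric we use a second tree, that of the $2$-connected components, or blocks. Once this tree is known to be critical with exponential moments, the argument is standard, see \cite{Stu,FlS}. We include it for completeness.

\begin{proof}[Proof of Theorem \ref{thm:geo} (ii)]
The quantities $L-1$, $|V(\m)|-1$ and $|A|$ add up when two maps are glued at a vertex. So the weight $\wt(\m)=\sum_A\wt(\m,A)/(Nu)$ is the product of the weights of the blocks of $\m$. A map consists of its root block with a possibly trivial map inserted in each corner. This gives Tutte's equation \cite{Tut}
$$\mathcal M(z)=B\big(z\mathcal M(z)^2\big),\qquad\text{where }\mathcal M=1+\frac Z{Nu},\quad B(y)=1+\sum_{\text{blocks }\mathfrak b}\wt(\mathfrak b)\,y^{|E(\mathfrak b)|}.$$
In case (A), $\mathcal M$ and $y=z\mathcal M^2$ are analytic in $\tau$ with nonzero derivatives at $0$. Hence $B$ is analytic at $y_c=y|_{\tau=0}$. By Pringsheim's theorem, its radius of convergence is larger than $y_c$. As $z=y/B(y)^2$ and $\dot z(0)=0$, we have $2y_cB'(y_c)=B(y_c)$. So the law $\mu$ with generating function $B(y_cr^2)/B(y_c)$, in the variable $r$, has mean $1$ and some exponential moments.

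In the block tree, a block with $k$ edges has $2k$ children, one per corner, and trivial maps are leaves. Under $\mathbb P_n$, this is a $\mu$-Galton--Watson tree conditioned to have $2n+1$ nodes, an event of probability of order $n^{-3/2}$. Given the tree, the blocks are independent, with laws proportional to $\wt$ \cite{AB,FlS}. Each non-root node $\mathsf a$ is a corner of a block, located at a vertex $\pi(\mathsf a)$ of $M_n$. The map $\pi$ sends the uniform measure to the degree measure. Let $d(\mathsf a)$ be the distance from the root vertex to $\pi(\mathsf a)$. It is the sum, over the ancestors of $\mathsf a$, of the distance inside the block between its root and the relevant corner.

Consider the unconditioned tree. By the many-to-one formula, the expected number of nodes at height $h$ with $d(\mathsf a)$ in a given set is the probability that a sum of $h$ i.i.d.\ variables lies in this set. These variables have some exponential moments and a mean $\kappa>0$. Fix $\varepsilon>0$. By Chernoff's bound, all nodes satisfy
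$$\big|d(\mathsf a)-\kappa|\mathsf a|\big|\le\varepsilon|\mathsf a|+n^{1/4}$$
outside an event of probability $O(e^{-cn^{1/4}})$, where $|\mathsf a|$ is the height. Similarly, the first $2n+1$ blocks have at most $\log^2n$ edges outside an event of superpolynomially small probability. Both bounds therefore hold with high probability after conditioning.

The distance between $\pi(\mathsf a)$ and $\pi(\mathsf a')$ is $d(\mathsf a)+d(\mathsf a')-2d(\mathsf a\wedge\mathsf a')$, up to twice the size of the largest block. The height of the tree is of order $\sqrt n$. So $\pi$ multiplies distances by $\kappa$, up to a uniform error $o(\sqrt n)$ in probability. We conclude by Aldous' theorem \cite{Ald}, which states that the conditioned tree, rescaled by $n^{-1/2}$, converges to a multiple of $\mathcal T_{\mathbf e}$.
\end{proof}

\section{Comments}

\subsection{At most four states}

Our theorems do not cover $q\le4$. Proposition \ref{prop:lambda} then gives $\lambda<1$ for any pair of disjoint intervals, so stability no longer prevents the intervals from touching. This is the non-generic critical point of \cite{BBG2}.

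Our formulas can nevertheless be compared with known ones, in a purely formal way. As $\vartheta\to0$, the function $P$ becomes an affine function of $\cos(\pi s/\vartheta)$, up to an exponentially small relative error. Make this replacement in \eqref{eq:U}, and then take $\vartheta=\mathrm i\pi/4$ and $u=\sqrt2$, which corresponds to the Ising model. One finds $1+v\sqrt2=(3+\sqrt5)/2$ and $z_c=(3\sqrt5-5)/60$. These are the critical values obtained by Bernardi \& Bousquet-M\'elou \cite{BBM}.

\subsection{Conjectures on the other scaling limits}

We have identified the scaling limit of the map only for $v_-<v<v_+$. Theorem \ref{thm:exp} shows that the three exponents are those of block-weighted maps \cite{FlS}, and this suggests the two other limits. We conjecture that $n^{-1/3}\cdot M_n$ converges to a multiple of the stable tree of index $3/2$ when $v=v_\pm$, and that $n^{-1/4}\cdot M_n$ converges to a multiple of the Brownian sphere when $v\notin[v_-,v_+]$. Both statements require estimates on distances inside large blocks, which we have not established.

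\appendix
\section{Appendix: two technical points}

\subsection{The circle of convergence}

\begin{lemma}\label{lem:circle}
The series $g_j^{(i)}$ and $W_2^{(i)}$ are analytic at every point $z_0\ne z_c$ with $|z_0|=z_c$.
\end{lemma}

\begin{proof}
We work in the space $H$ attached to $X(z_c)$. The coefficients of $z^0$ and $z^1$ in $g_j^{(i)}$ are positive, so $|g_j^{(i)}(z_0)|<g_j^{(i)}(z_c)$. Let $F^\flat$ be the pair of series whose coefficients are the midpoints of these two numbers. At $(z_c,F^\flat)$, the smallest solutions of \eqref{eq:BDG} satisfy $R_i^\flat<R_i$ and $S_i^\flat<S_i$. Therefore $m_i^{+\flat}>0$. Also $\lambda^\flat<1$, because $\chi$ is strictly increasing in each $R_i$ and $S_i$.

By the implicit function theorem, \eqref{eq:BDG} keeps a solution with $b_i<r_i$ when $z_c$ is slightly increased and a nonnegative element of $H$ of small norm is added to $F^\flat$. By (B1) and the bound $W_k\le ub^k$, the series $\Phi$ then converges in $H$ and is bounded there. By domination, $\Phi$ is analytic near $(z_0,F(z_0))$, and so are the $W_2^{(i)}$ as functions of $(z,F)$. The Jacobian matrix of $\Phi$ at this point is dominated entrywise by $K^\flat$, so its spectral radius is smaller than $1$. The implicit function theorem, applied to $F=\Phi(z,F)$, extends $F(z)$ analytically around $z_0$.
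\end{proof}

\subsection{Asymptotics of the threshold}

Let $u=1$. Since $U$ is monotone, it suffices to exhibit a root of $U(s)=1$.

As $q\downarrow4$, set $\epsilon=e^{-\pi^2/\vartheta}$, so that $\epsilon\sim\exp(-2\pi^2/\sqrt{q-4})$. The equation $U(s)=1$ is equivalent to $P''(s)/P'(s)=\tanh(s-\vartheta/2)$. By Poisson summation, $P$ is an affine function of
$$\sum_{k\ge1}\frac{k\cos(k\pi s/\vartheta)}{\sinh(k\pi^2/\vartheta)} .$$
Write $\pi s/\vartheta=\pi/2-\epsilon r$ with $r$ bounded. Then $P''/P'=(\pi\epsilon/\vartheta)(r-8+o(1))$, whereas $\tanh(s-\vartheta/2)=O(\vartheta\epsilon)$. So there is a root with $r\to8$, and $v_+-1\sim4(\vartheta/2-s)/\vartheta\sim32\epsilon/\pi$.

As $q\to\infty$, take $s=\vartheta/3+O(1)$. Then $P(s)=4e^{-s}-8e^{-2s}+O(e^{-3s})$, and this expansion can be differentiated. The numerator of $U$ is equivalent to $-8e^{\vartheta-3s}$ and its denominator tends to $-4$. So the root satisfies $e^{3s}\sim2e^\vartheta$, and $v_+\sim e^{\vartheta-2s}\sim(\sqrt q/4)^{1/3}$.

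\end{document}
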